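\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=32mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Deformation Classes of Fano and Calabi--Yau Varieties]
{Deformation Classes of Fano and Calabi--Yau Varieties with Toric Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
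We classify Fano varieties with Gorenstein toric degenerations, in every dimension, up to $\QQ$-Gorenstein deformation through semi-log-canonical Fano varieties. The Hilbert polynomial is a complete invariant. We prove the same for polarized Calabi--Yau varieties that degenerate to a sphere of toric varieties.
\end{abstract}

\maketitle

\noindent Akhtar \emph{et al.}~\cite{ACC} proposed to classify del~Pezzo surfaces by degenerating them to toric surfaces and comparing the resulting polygons by piecewise-linear maps. We carry out a classification of this kind in all dimensions, for Gorenstein toric degenerations, allowing deformations to pass through semi-log-canonical varieties. Theorem~\ref{thm:A} treats Fano varieties and Theorem~\ref{thm:B} treats Calabi--Yau varieties. Both are analogues of Hartshorne's theorem that Hilbert schemes are connected~\cite{Har}, in which every fibre is required to remain Fano or Calabi--Yau.

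\section*{Basic Concepts}

\noindent We work over $\CC$. A \emph{Fano variety} is a connected projective semi-log-canonical (slc) variety $X$, possibly reducible, with $-K_X$ ample. A \emph{qG-family} is a flat projective family of Fano varieties over a smooth connected curve such that all reflexive powers of the relative dualizing sheaf are flat and commute with base change. Fano varieties joined by a chain of qG-families are \emph{qG-deformation equivalent}. The function $k\mapsto\chi(X,-kK_X)$ is an invariant of this relation. For Gorenstein $X$ it is the \emph{Hilbert polynomial}.

Let $N\cong\ZZ^n$ and $M$ be dual lattices. A lattice polytope $P\subset N_\RR$ with the origin in its interior is \emph{reflexive} if its dual $Q\subset M_\RR$ is also a lattice polytope. The toric varieties $X_P$ given by the spanning fans of reflexive polytopes are exactly the normal Gorenstein toric Fano varieties. A \emph{piecewise-linear automorphism} of $M$ is a homeomorphism of $M_\RR$ that is given by an element of $GL(M)$ on each cone of some complete rational fan. Mutations~\cite{ACGK,GU} act on dual polytopes by maps of this kind.

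A \emph{lattice complex} is a finite polyhedral complex of lattice polytopes, glued along faces by integral affine isomorphisms. It is a \emph{lattice sphere} if it is a PL sphere. A rational point has \emph{denominator} $q$ if $q$ is the least common denominator of its coordinates, and all other points are \emph{irrational}. The \emph{Ehrhart polynomial} $E_B(k)$ of a lattice complex $B$ counts the points with denominator dividing $k$. The cones over the cells of $B$ form a cone complex $\Sigma_B$, graded so that $B$ lies in degree~$1$.

For any cone complex $\Sigma$, the ring $\CC[\Sigma]$ has a basis $x^u$ indexed by lattice points. The product $x^ux^v$ is $x^{u+v}$ if $u$ and $v$ lie in a common cone, and is zero otherwise. We write $X_B=\Proj\CC[\Sigma_B]$. This is a polarized union of toric varieties.

A \emph{$\ZZ$-function} is a continuous function which, locally and on each cell, is pieced together from finitely many integral affine functions, that is, affine functions with integer coefficients and integer constant term. We define \emph{$\ZZ$-maps} in the same way. An \emph{isomorphism} is a $\ZZ$-map whose inverse is a $\ZZ$-map. Isomorphisms preserve denominators and volume, but they need not take cells to cells.

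\section*{Theorem A}

\begin{dfn}
A Gorenstein Fano variety $X$ is of \emph{class GTG} if there is a reflexive polytope $P$ such that $X$ and $X_P$ are fibres of one qG-family.
\end{dfn}

\noindent This is the Gorenstein form of the class TG of~\cite{ACC}.

\begin{mainthm}\label{thm:A}
Let $P,P'\subset N_\RR$ be reflexive polytopes, with duals $Q,Q'$. The following are equivalent:
\begin{enumerate}[\upshape(1)]
\item $X_P$ and $X_{P'}$ are qG-deformation equivalent;
\item $X_P$ and $X_{P'}$ have the same Hilbert polynomial;
\item there is a piecewise-linear automorphism $\psi$ of $M$ with $\psi(Q)=Q'$;
\item there are qG-families over $\mathbb{A}^1$, with general fibres $X_P$ and $X_{P'}$, that have the same special fibre.
\end{enumerate}
In particular, two Fano varieties of class GTG are qG-deformation equivalent if and only if they have the same Hilbert polynomial.
\end{mainthm}

The equivalence of (1) and (3) has the shape of Conjecture~A in~\cite{ACC}, which matches mutation classes of polygons with deformation classes of surfaces with cyclic quotient singularities. See~\cite{KNP,Corti} for work on that conjecture and~\cite{Ilten} for the deformation attached to a mutation. Theorem~\ref{thm:A} does not contain the conjecture. We do not treat non-reflexive polytopes, and both of our equivalence relations are coarser: we allow reducible fibres, and we do not factor $\psi$ into mutations of convex polytopes. In exchange we get a complete answer in every dimension.

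The closest earlier results concern low dimensions. Christophersen--Ilten~\cite{CI} use Stanley--Reisner degenerations to locate toric Fano threefolds of degree at most~$12$ in their Hilbert schemes. Ascher \emph{et al.}~\cite{ABB} show that the Type~III limits of plane curve pairs of a given degree are all S-equivalent, and Blum--Liu~\cite{BL} degenerate Type~III surface pairs to unions of toric surfaces.

\section*{Theorem B}

\noindent A \emph{polarized Calabi--Yau variety} $(X,L)$ is a connected projective slc variety with $\omega_X\cong\oo_X$, together with an ample line bundle. Families of these are flat, polarized, and over smooth connected curves, and we define deformation equivalence by chains of such families.

\begin{dfn}
A polarized Calabi--Yau variety $(X,L)$ is of \emph{class TG} if there are $k\geq1$ and a lattice sphere $B$ such that $(X,L^k)$ and $X_B$ are fibres of one family.
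\end{dfn}

\noindent Examples are general Calabi--Yau complete intersections in projective space and general anticanonical hypersurfaces in the varieties $X_P$. Degenerations of this type are the starting point of the Gross--Siebert program~\cite{GS}.

\begin{mainthm}\label{thm:B}
Let $(X,L)$ and $(X',L')$ be polarized Calabi--Yau varieties of class TG. They have the same Hilbert polynomial if and only if $(X,L^k)$ and $(X',L'^k)$ are deformation equivalent for some $k\geq1$.
\end{mainthm}

\noindent One may compare Reid's speculation~\cite{Reid} that Calabi--Yau threefolds are all connected by contractions and smoothings. Theorem~\ref{thm:B} uses no birational modifications, and it keeps track of the polarization.

\section*{Lattice Spheres}

\noindent Both theorems rest on the following statement.

\begin{thm}\label{thm:spheres}
Lattice spheres with the same Ehrhart polynomial are isomorphic.
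\end{thm}

\noindent Piecewise integral homeomorphisms of the plane were studied by Greenberg~\cite{Gre}. There is also a version of the problem without continuity, posed for lattice polytopes by Haase--McAllister~\cite{HM}. Betke--Kneser~\cite{BK} had solved it stably. It was solved in dimension three by Erbe--Haase--Santos~\cite{EHS} and in general by Liu--Tang--Tao~\cite{LTT}. We need continuity in order to build a degeneration, and we do not use these results. We do borrow two ideas from the theory of dissections. Proposition~\ref{prop:cancel} follows the strategy of Zylev~\cite{Zylev}, and Lemma~\ref{lem:reduce} uses the Betke--Kneser reduction of multiplicities.

\section*{The Proof of Theorems A and B}

\noindent In this section we assume Theorem~\ref{thm:spheres}. A subdivision of a cone complex $\Sigma$ is \emph{projective} if it is cut out by the domains of linearity of a continuous function $\xi\geq0$ which is convex on each cone of $\Sigma$ and integer-valued on lattice points. Star subdivisions are projective, and so are composites of projective subdivisions.

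\begin{lem}\label{lem:common}
Let $B$ and $B'$ be isomorphic lattice complexes, and use the isomorphism to identify the spaces underlying $\Sigma_B$ and $\Sigma_{B'}$. There is a unimodular simplicial cone complex $\Sigma$ that is a projective subdivision of both.
\end{lem}

\begin{proof}
After star subdivisions, $\Sigma_B$ is simplicial and so embeds in a vector space as a union of coordinate cones. Cutting by finitely many rational hyperplanes gives a projective subdivision $\Sigma_1$ of $\Sigma_B$ that refines $\Sigma_{B'}$. Likewise there is a projective subdivision $\Sigma_2$ of $\Sigma_{B'}$ that refines $\Sigma_1$. The function that defines $\Sigma_2$ is convex on the cones of $\Sigma_1$, so $\Sigma_2$ is projective over $\Sigma_1$, and hence over $\Sigma_B$. Further star subdivisions make it unimodular.
\end{proof}

When $B$ is a sphere, $\CC[\Sigma]$ is the Stanley--Reisner ring of a simplicial sphere, with weighted variables. Such a ring is Gorenstein, and is isomorphic to its canonical module as a multigraded module~\cite[\S\S5.6--5.7]{BH}.

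\begin{proof}[Proof of Theorem~\ref{thm:A}]
The implications (4)$\Rightarrow$(1)$\Rightarrow$(2) are clear. Let $w$ be the homogeneous function on $M_\RR$ that equals $1$ on $\partial Q$. Since $P$ is reflexive, $w$ is a primitive integral linear form on the cone over each facet of $Q$. Thus $\Sigma_{\partial Q}$ is the spanning fan of $Q$, with lattice $M$ and grading $w$, and
\[
E_{\partial Q}(k)=\chi(X_P,-kK_{X_P})-\chi(X_P,-(k-1)K_{X_P}).
\]
If (2) holds then Theorem~\ref{thm:spheres} gives an isomorphism $\partial Q\cong\partial Q'$. Its homogeneous extension proves~(3).

Assume (3), and take $\Sigma$ as in Lemma~\ref{lem:common}. Let $\xi$ define $\Sigma$ as a subdivision of $\Sigma_{\partial Q}$. After adding a large multiple of $w$, the function $\xi$ is convex on $M_\RR$ and its domains of linearity are the maximal cones of $\Sigma$. Let $\cA$ be the span of the monomials $t^ix^uy^j$ with $u\in M$, $i\geq\xi(u)$ and $j\geq w(u)$, graded by $j$. This is a free $\CC[t]$-algebra. Its fibres over $t\neq0$ are the anticanonical ring of $X_P$, and its fibre over $t=0$ is $\CC[\Sigma][y]$, where $\deg y=1$. The latter ring is Gorenstein, with canonical module generated in degree~$1$. Since $\cA$ is positively bigraded, the same holds for $\cA$.

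The sheaves $\oo(k)$ on $\Proj\cA$ are locally direct summands of localizations of $\cA$. They are therefore flat and Cohen--Macaulay, and they commute with base change. The sheaf $\oo(1)$ is invertible where $y\neq0$. It is also invertible at the generic points of $y=0$ in each fibre, because $w$ is primitive. Hence $\oo(-k)$ is the $k$th reflexive power of the relative dualizing sheaf.

The special fibre $\Proj\CC[\Sigma][y]$ is Cohen--Macaulay and has normal crossings in codimension one. Its normalization is a disjoint union of toric varieties on which the conductor is part of the toric boundary. It is thus an slc Fano variety, and $\Proj\cA$ is a qG-family. The same construction for $Q'$ has the same special fibre. This proves~(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
One direction is clear. Suppose that the Hilbert polynomials agree. Replacing $k$ by a multiple dilates the sphere, so we can choose one $k$ such that $(X,L^k)$ and $(X',L'^k)$ degenerate to $X_B$ and $X_{B'}$. Then $E_B=E_{B'}$, so $B\cong B'$. Take $\Sigma$ as in Lemma~\ref{lem:common}, defined over $\Sigma_B$ by $\xi$.

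The span of the $t^ix^u$ with $i\geq\xi(u)$ is a subalgebra of $\CC[\Sigma_B][t]$. It is free over $\CC[t]$, with general fibre $\CC[\Sigma_B]$ and special fibre $\CC[\Sigma]$. As before it is Gorenstein, now with canonical module generated in degree~$0$. So its $\Proj$ is a family of slc varieties with trivial dualizing sheaf, polarized by a sufficiently divisible $\oo(l)$. The family built from $B'$ has the same special fibre.
\end{proof}

\section*{The Proof of Theorem~\ref{thm:spheres}}

\noindent Let $d$ be the dimension of the spheres. If $d\leq2$ then both have unimodular triangulations, with the same number of vertices. For $d\leq1$ this suffices. For $d=2$ the triangulations are related by diagonal flips~\cite{Wagner}. A flip exchanges the two triangulations of a unit square, so it is an isomorphism.

From now on $d\geq3$. We put $m=d-1$ and write points of $\RR^d$ as $(y,s)\in\RR^m\times\RR$. We will pass from one sphere to the other by inserting and removing lens-shaped regions. We show that the place of an insertion does not matter, that insertions can be cancelled, and that the net insertion is determined by the change in the Ehrhart polynomial.

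We use three classical results on simplicial complexes. PL homeomorphic complexes are related by edge subdivisions and their inverses (Alexander~\cite{Alex}; see also~\cite{LN}). PL spheres of the same dimension are related by bistellar moves (Pachner~\cite{Pachner}). The closure of the complement of a full-dimensional PL ball in a PL sphere is a PL ball (Newman; see~\cite[3.13]{RS}).

\subsection*{Charts}
A \emph{chart} is an isomorphism from an open subset of $\RR^d$ onto an open subset of the space in question. A \emph{$\ZZ$-manifold} is a space covered by compatible charts. We write $\nu_q(\Omega)$ for the number of points of denominator $q$ in a set $\Omega$, and $\varphi$ for Euler's function. A set is \emph{$R$-free} if it has no point of denominator at most $R$. We use the following elementary facts freely.

\begin{enumerate}[(Z1)]
\item If $A$ is compact and $U\supset A$ is open, there is a $\ZZ$-function $\beta\geq0$ with compact support in $U$ that is as large as we like on $A$. We call $\beta$ a \emph{bump}. By repeatedly subtracting $\min(f,\beta)$, we can write a compactly supported $\ZZ$-function $f\geq0$ as a sum of such functions subordinate to any open cover. Two decompositions of $f$ have a common refinement. The formula $\max(\theta-\beta,\min(\theta+\beta,\theta'))$ \emph{interpolates} between two $\ZZ$-functions $\theta$ and $\theta'$, and stays between them.
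\item The values of integral affine functions form the group $\frac1q\ZZ$ at a point of denominator $q$, and a dense group at an irrational point. So on a compact $R$-free set there is a $\ZZ$-function with values in any given open interval longer than $1/R$. For a positive interval, patch local choices $\theta_i$ by $\max_i\min(\theta_i,\beta_i)$.
\item For $e\geq2$, the group $SL_e(\ZZ)\ltimes\ZZ^e$ is transitive on the points of $\RR^e$ of each denominator, and irrational points have dense orbits. A non-empty open set contains at least a constant times $q^e$ points of denominator $q$, for large $q$.
\item By duality, a compact polyhedron $Z$ with $H^{d-1}(Z;\ZZ/2)=0$ does not separate a connected $d$-manifold. This applies to graphs and to polyhedra that deformation retract to a polyhedron in $\RR^m$.
\end{enumerate}

For a simplicial complex $L$, let $C(L)$ be the cone complex with one standard orthant for each simplex.

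\begin{lem}\label{lem:charts}
A lattice complex that is a PL $e$-manifold is locally isomorphic to $\RR^e$ at interior points and to $\RR^{e-1}\times[0,\infty)$ at boundary points. The same holds for $C(L)$ if $L$ is a PL sphere or ball of dimension $e-1$.
\end{lem}

\begin{proof}
Subdividing an edge of $L$ gives a unimodular star subdivision of $C(L)$. So by Alexander's theorem $C(L)$ is isomorphic to a vector space or a half-space. Now triangulate the lattice complex and consider an interior point of a simplex $\tau$. The tangent cones along $\tau$, modulo the affine span of $\tau$, form a cone complex over the link. Choose a unimodular subdivision $C(L)$ of it, and lift the generator of each ray to a lattice vector. This identifies our complex locally with the product of $C(L)$ and the affine span of $\tau$.
\end{proof}

Any isomorphism between boundary germs extends to the half-spaces, as a product with the identity.

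\subsection*{Moving Germs and Arcs}
Write $\Aut_c(\Omega)$ for the group of compactly supported automorphisms of a $\ZZ$-manifold $\Omega$.

\begin{lem}\label{lem:germs}
Let $\Omega$ be a connected oriented $\ZZ$-manifold of dimension $d$.
\begin{enumerate}[\upshape(a)]
\item Every irrational point has a dense orbit under $\Aut_c(\Omega)$.
\item If $c$ and $c'$ are oriented charts defined near an irrational point $p\in\RR^d$, then $h\circ c=c'$ near $p$ for some $h\in\Aut_c(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that $\Omega$ is an open cube. Suppose that the coordinate $x_k$ of $p$ is irrational, and let $i,j,k$ be distinct. Let $\theta$ be an integral affine function of $x_k$ whose value $\lambda$ at $p$ is small. Choose integral affine functions $a,b$ of $x_k$ such that $p$ and $p+\lambda e_i$ lie on one side of a small square
\[
\rho:=\max(|x_i-a|,|x_j-b|)=\text{constant}
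\]
in the $(x_i,x_j)$-plane. Slide each such square along itself by the distance $\min(|\theta|,\beta)$, where $\beta$ is a bump in $\rho>0$ and the other $d-2$ coordinates. This is an automorphism with small support, and it takes $p$ to $p+\lambda e_i$. Such moves bring each coordinate other than $x_k$ to an irrational value close to any target. We then use one of these coordinates to move $x_k$.

(b) Say that local isomorphisms $c,c'$ into $\Omega$ \emph{match} at an irrational point if the conclusion holds there. Suppose that $c,c'$ are charts on a connected set $V$ and that they match at $p$ by means of $h$. Given another irrational point $p'\in V$, use (a) to find $k\in\Aut_c(V)$ that takes $p'$ very close to $p$. Then $(c'k^{-1}c'^{-1})\,h\,(ckc^{-1})$ shows that they match at $p'$. It follows that local isomorphisms on a connected domain match either at all irrational points or at none.

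By (a) we may assume that $c(p)$ and $c'(p)$ lie in an open cube $C$ of one chart. After moving $p$ slightly and changing coordinates in the source, we may assume that $c$ is the identity and that $c'=g\in SL_d(\ZZ)\ltimes\ZZ^d$. We may also choose $p$ and a second point $p_0\in C$ with algebraically independent coordinates. The segment $\alpha=[p_0,p]$ then meets no rational line and is parallel to no rational hyperplane. It suffices to find a local isomorphism $F$ near $\alpha$, with values in $C$, which is the identity near $p_0$ and is $g$ near $p$. Indeed $F$ then matches the identity at $p_0$, hence at $p$.

Let $F=(F_1,\dots,F_d)$ be any local isomorphism near $\alpha$, and put $F^{(i)}=(F_j)_{j\neq i}$. Adding to $F_i$ a function $\theta$ that is locally a $\ZZ$-function of $F^{(i)}$ gives another local isomorphism. We claim that $\theta$ can be chosen to equal given integral affine functions of $F^{(i)}$ near the ends of $\alpha$, and to approximate on $\alpha$ any continuous function with these end values. The values of $F^{(i)}$ on $\alpha$ are irrational points, since $\alpha$ meets no rational line. So local approximations exist by (Z2). We interpolate between them near points where $F$ is affine, where each $F_j$ is strictly monotone along $\alpha$. This proves the claim.

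Now $g$ is a product of maps that add to one coordinate an integral affine function of the others. Starting from the identity, the claim therefore produces an $F$ with the required germs at $p_0$ and $p$. Applying it once more to each coordinate, with $\theta=0$ near both ends, puts $F(\alpha)$ inside $C$.
\end{proof}

Rational points cannot be moved in this way, because there are only finitely many of each denominator. We join them by arcs instead.

\begin{lem}\label{lem:arcs}
Let $x\in\QQ^m$ have denominator $r$, let $\ell$ be an integral affine function on $\RR^m$, and put $b=\ell(x)$. Let $I=\{x\}\times[a,b]$, where $a\in\QQ$ and $b-\frac1r\leq a<b$. Let $\Omega$ be a connected open subset of an oriented $\ZZ$-manifold, with $\nu_q(\Omega)\geq\varphi(q)$ for every proper multiple $q$ of $r$.

Let $c_a,c_b$ be oriented charts, defined near the ends of $I$, that take these ends to distinct points outside $\Omega$. Suppose that $c_a$ takes interior points of $I$ into $\Omega$, and that $c_b$ takes points with $s<\ell(y)$ into $\Omega$. Then there is a chart defined near $I$ that agrees with $c_a$ and $c_b$ near the ends and takes the interior of $I$ into $\Omega$.
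\end{lem}

\begin{proof}
The rational interior points of $I$ have denominators $q=rk$ with $k\geq2$, and there are at most $\varphi(k)\leq\varphi(q)$ of each. Fix an irrational $s_1$ slightly greater than $a$. We can choose an injection $\iota$ from these rational points to $\Omega$ that preserves denominators and agrees with $c_a$ below level $s_1$.

For each $t\in[s_1,b)$ use (Z3) to choose an oriented chart $c_t$ near $(x,t)$ with values in $\Omega$, such that $c_t(x,t)=\iota(x,t)$ if $t$ is rational. For $t\in[s_1,b]$ choose a closed cube $C_t$ centred at $x$ and a closed interval $J_t$ centred at $t$, with $C_t\times J_t$ in the domain of $c_t$. Let $C_t(s)$ be the interior of $C_t$ if $t<b$, and the part of that interior where $\ell(y)>s$ if $t=b$. For $s<b$ this convex set contains a fixed half of the interior of $C_t$.

Since $m\geq2$, we can shrink $J_t$ so that the following holds. For each rational $s\in J_t$ with $s\neq t$ and $s<b$, of denominator $p$ say, $C_t(s)$ contains more than $rp$ points of $x+\frac1p\ZZ^m$. By compactness there are irrational numbers $s_1<\dots<s_k$ and points $t_i\in[s_i,s_{i+1}]\subset J_{t_i}$, where $s_{k+1}=t_k=b$. Let $\Pi_i$ be the finite set of points $\iota(x,t_j)$ with $i\leq j<k$ and $t_j$ rational.

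Suppose that we have a chart $e$ near $\{x\}\times[a,s_i]$ which equals $c_a$ near level $a$ and takes $\{x\}\times(a,s_i]$ into $\Omega\setminus\Pi_i$. For $i=1$ we take $e=c_a$. Write $c=c_{t_i}$. By Lemma~\ref{lem:germs}, applied to $\Omega\setminus\Pi_i$, we may assume that $e=c$ near $(x,s_i)$. Put
\[
A=e(\{x\}\times[a,s_i])\cup\Pi_{i+1}.
\]
We look for a $\ZZ$-map $\theta\colon[s_i,s_{i+1}]\to\RR^m$, zero near $s_i$ and near $b$, such that $x+\theta(s)\in C_{t_i}(s)$ and $c(x+\theta(s),s)\notin A$ whenever $s_i<s<b$.

Such maps exist locally. Near $s_i$, and near $t_i$ if this is rational, $\theta=0$ will do. At any other rational $s$, the more than $rp$ candidate points all have the same denominator $q\leq rp$ as $(x,s)$, whereas $A\cap\Omega$ has at most $\varphi(q)$ points of that denominator. At an irrational $s$ the candidates are dense. Only finitely many points at this level are excluded, because $A$ is a finite union of rational segments and points.

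We patch the local solutions at irrational levels. There the set of allowed values is connected, since $m\geq2$. Any two candidates are thus joined by a chain of candidates in which consecutive terms span a box of allowed values. This persists at nearby levels, so we can interpolate coordinate by coordinate.

The map $(y,s)\mapsto c(y+\theta(s),s)$ now extends $e$ to a local isomorphism that is injective on $\{x\}\times[a,s_{i+1}]$. It is therefore a chart near this segment, and the induction continues.
\end{proof}

\subsection*{Insertion}
A \emph{height} is a compactly supported $\ZZ$-function $f\geq0$ on a $\ZZ$-manifold of dimension $m$. Heights $f$ and $f'$ are \emph{equivalent} if $f=\sum f_i$ and $f'=\sum f_i\circ\alpha_i^{-1}$, where the $f_i$ are heights and $\alpha_i$ is an isomorphism from a neighbourhood of $\supp f_i$ to an open subset of the domain of $f'$. By (Z1) this is an equivalence relation. The classes form a commutative monoid under disjoint union, and we let $G$ be its group completion.

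\begin{dfn}
A \emph{wall} in a $\ZZ$-manifold $B$ consists of a $\ZZ$-manifold $Y$, a function $\kappa$ on $Y$ some positive integer multiple of which is a $\ZZ$-function, and an embedding of the graph of $\kappa$ as a two-sided hypersurface in $B$. We require that near each point the embedding extends to an isomorphism from an open subset of $Y\times\RR$ to an open subset of $B$, respecting the sides. The wall is \emph{straight} if $\kappa=0$.

Given a height $f$ on $Y$, we form $B[f]$ by cutting $B$ along the part of the wall over $\supp f$ and \emph{inserting} the \emph{lens}
\[
\{(y,s): y\in\supp f,\ \kappa(y)\leq s\leq\kappa(y)+f(y)\}.
\]
\end{dfn}

\noindent Since $(y,s)\mapsto(y,s+f(y))$ is an isomorphism, $B[f]$ is again a $\ZZ$-manifold. It contains the same wall, and $B[f][g]=B[f+g]$. Insertion decreases neither the volume nor any $\nu_q$, and it is unaffected by the reflection $s\mapsto-s$. By Lemma~\ref{lem:charts}, a subcomplex of a lattice sphere that bounds a ball is a straight wall.

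\begin{lem}\label{lem:transfer}
Let $B$ be an oriented $\ZZ$-manifold of dimension $d$. Let $f$ be a height on a wall and $f'$ an equivalent height on a straight wall, with supports disjoint in $B$. Let $\Omega$ be a connected open set that misses both supports. Suppose that $\Omega$ contains one side of the first wall near each point of $\supp f$, and both sides of the second wall near each point of $\supp f'$. Suppose also that $\nu_q(\Omega)\geq\varphi(q)$ whenever $q$ is a proper multiple of the denominator of a point of $\supp f\subset Y$.

Then there is an isomorphism $B[f]\cong B[f']$ that is the identity away from $\Omega$ and the supports.
\end{lem}

\begin{proof}
Write $f=\sum f_i$ as in the definition of equivalence, fix $x\in\supp f_i$, and put $\alpha=\alpha_i$. We find a neighbourhood $V$ of $x$ such that
\begin{equation}\label{eq:move}
B[g+u][g']\cong B[g][g'+u\circ\alpha^{-1}]
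\end{equation}
for all heights with $\supp u\subset V$, $g+u\leq f$ and $g'+u\circ\alpha^{-1}\leq f'$. The Lemma follows, by decomposing the $f_i$ further and moving one summand at a time.

Choose an oriented chart $c$ for the first wall over $x$, such that the side $s>\kappa(y)$ lies in $\Omega$. Choose an oriented chart $c'$ for the second wall with $c'(y,0)=\alpha(y)$; this may require a reflection in $s$.

Suppose that $x$ has denominator $r$. Choose an integral affine $\ell$ such that $\ell(x)$ is the least multiple of $1/r$ greater than $\kappa(x)$. Apply Lemma~\ref{lem:arcs} to $c$ and $c'(y,s-\ell(y))$. For small $V$ we get an embedded tube $\{y\in V,\ \kappa\leq s\leq\ell\}$ which runs through $\Omega$ from the first wall to the second. On either side of~\eqref{eq:move}, the tube and the parts of the lenses at its two ends together form a copy of
\[
\{y\in V,\ \kappa\leq s\leq \ell+g+u+g'\circ\alpha\}.
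\]
The identification of these two copies is the identity at the top, at the bottom, and over $V\setminus\supp u$. Extending it by the identity gives~\eqref{eq:move}.

Suppose that $x$ is irrational. Choose $\ell$ with $\ell(x)$ slightly greater than $\kappa(x)$. There is then a short tube in the chart $c$ from the first wall to the straight wall $s=\ell(y)$, which lies in $\Omega$. Similarly there is a short tube in $c'$ from a straight wall in $\Omega$ to the second wall. By Lemma~\ref{lem:germs}, an element of $\Aut_c(\Omega)$ takes one auxiliary wall to the other over a neighbourhood $V$ of $x$, preserving $y$. We move $u$ along the first tube, apply this automorphism, and move $u$ along the second tube.
\end{proof}

\subsection*{Cancellation}
We first show how to pack a height into a small cube.

\begin{lem}\label{lem:pack}
For each bounded set $D\subset\RR^m$ there is a constant $C_D$ with the following property. For each open cube $U=\prod U_i$ of side $\eta\leq1$ there is an $R$ such that every height $f$ with $R$-free support in $D$ is equivalent to a height $g$ supported in $U$, with $\max g\leq C_D\,\eta^{-m}\max f$.
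\end{lem}

\begin{proof}
Let $D\subset J^m$, where $J$ is a compact interval. Let $U_i'$ be $U_i$ with finitely many points removed. Generic real numbers $\theta_1,\dots,\theta_k$ spaced about $\eta/3$ apart satisfy $J\subset\bigcup_j(U_i'-\theta_j)$, where $k\leq C/\eta$ and $C$ depends only on $J$. For some $\varepsilon>0$, this remains true if the $\theta_j$ are moved by at most $\varepsilon$.

Suppose that, on the support of a height, $y_i$ lies in $J$ and some other coordinate $y_l$ is never a fraction of denominator at most $1/\varepsilon$. Cover the values of $y_l$ by intervals, no three of which meet, on each of which there are integral affine functions $\theta_j(y_l)$ within $\varepsilon$ of the $\theta_j$. Decompose the height according to the interval and to an index $j$ with $y_i+\theta_j(y_l)\in U_i'$, and apply the shears $y_i\mapsto y_i+\theta_j(y_l)$. This moves $y_i$ into $U_i'$, changes no other coordinate, and multiplies the maximum by at most $2k$.

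Let $\varepsilon_1$ be the constant for $U_1'=U_1$. For $i\geq2$ form $U_i'$ by removing the fractions of denominator at most $1/\varepsilon_1$, and let $\varepsilon$ serve for all of these. Put $R=\varepsilon^{-m}$. At each point of $\supp f$, some coordinate is not a fraction of denominator at most $1/\varepsilon$. After splitting $f$ into $m$ summands and permuting coordinates, we may assume that it is $y_1$. Use $y_1$ to move $y_2,\dots,y_m$, and then use $y_2$ to move $y_1$. We can take $C_D=m(2C)^m$.
\end{proof}

Call a compact connected orientable $\ZZ$-manifold of dimension $d$ \emph{rich} if $\nu_1\geq5$ and $\nu_q\geq6\varphi(q)$ for all $q\geq2$. A lattice $d$-sphere is rich, since any triangulation has at least five vertices and ten edges. Insertion preserves richness.

\begin{prop}\label{prop:cancel}
Let $B_0$ and $B_0'$ be rich, and let $f$ be a height on $\RR^m$. Suppose given a chart of each manifold, defined near $\supp f\times\{0\}$, and use the walls $s=0$ in these charts. Then $B_0\cong B_0'$ if and only if $B_0[f]\cong B_0'[f]$.
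\end{prop}

\begin{proof}
We prove both implications together. In each case the given isomorphism provides one manifold $B$ with two charts $c$ and $c'$. These are defined near $\supp f\times\{0\}$ in the first case, and near the lens of $f$ in the second.

Let $g\leq f$ be a height. In the first case let $Z_c(g)=c(\supp g\times\{0\})$, and let $B_c(g)$ be the result of inserting $g$ there. In the second case let $Z_c(g)$ be the image of the lens of $g$, and let $B_c(g)$ be the result of collapsing the vertical segments of this lens. All the manifolds $B_c(g)$ and $B_{c'}(g)$ are rich, with volume at least some fixed $v>0$, and each has a chart of the same kind for $f-g$. We must show that $B_c(f)\cong B_{c'}(f)$. We can thus treat the summands of $f$ one after another.

Suppose that $c''$ is a chart of the same kind, or a disjoint union of such charts, for a height $g''$ equivalent to $g$. Suppose that $Z_c(g)$ and $Z_{c''}(g'')$ are disjoint and lie in a connected open set $U$. Their complement $\Omega$ in $U$ is connected by (Z4). If $\Omega$ has enough rational points, Lemma~\ref{lem:transfer} gives an isomorphism
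\begin{equation}\label{eq:third}
B_c(g)\cong B_{c''}(g'')
\end{equation}
that is the identity outside $U$. In the second case we apply that Lemma to the manifold in which both lenses are collapsed.

A \emph{system of rooms} is a finite set of closed cubes in charts of $B$, together with a ball $\Omega_0$ and a number $R_0\geq1$. We require that the cubes and $\Omega_0$ are disjoint from each other and from $Z_c(f)\cup Z_{c'}(f)$, that the cubes are $R_0$-free, and that $\nu_q(\Omega_0)\geq6\varphi(q)$ for $q>R_0$. We also allow the empty system. In each of the manifolds $B_c(g)$ and $B_{c'}(g)$, the complement $U$ of the rooms is connected, contains all points of denominator~$1$, and has $\nu_q(U)\geq6\varphi(q)$ for $q\geq2$.

\smallskip
\emph{Step 1. Given a system of rooms and a rational point $x\in\supp f$, there are a height $g\leq f$, equal to $f$ near $x$, and an isomorphism $B_c(g)\cong B_{c'}(g)$ that is the identity on the rooms.}

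Let $x$ have denominator $r$, and choose an integral affine $\ell$ with $\ell(x)=1/r$. Put $g=\min(f,\max(\ell,0),\beta)$, where $\beta$ is a bump at $x$ with small support. Then $g(x)=1/r$ if $f(x)>0$, and $g=f$ near $x$ if $f(x)=0$. So it suffices to treat this $g$ and repeat.

As $\supp\beta$ shrinks, $Z_c(g)$ and $Z_{c'}(g)$ shrink to $c(I)$ and $c'(I)$, where $I$ is either the point $(x,0)$ or the segment $\{x\}\times[0,1/r]$. We have $\nu_q(I)\leq2\varphi(q)$. If $I$ is a segment and $r=1$ then $\nu_1(B)\geq6$, since $B_c(g)$ is rich. In all cases, therefore, $U\setminus(c(I)\cup c'(I))$ contains at least two points of denominator $r$, and at least $2\varphi(q)$ points of each denominator $q\geq2$. By Lemma~\ref{lem:arcs}, or by (Z3) if $I$ is a point, there is a chart $c''$ near $I$ with values in this set.

If $\supp\beta$ is small enough then $Z_{c''}(g)$ misses $Z_c(g)$ and $Z_{c'}(g)$. Moreover all three sets miss a fixed ball in $U$, and their only points of small denominator are those on the three images of $I$. Hence~\eqref{eq:third} applies twice, and $B_c(g)\cong B_{c''}(g)\cong B_{c'}(g)$.

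\smallskip
\emph{Step 2. Let $\supp f$ lie in a cube $D$. The Proposition holds if $f\leq\delta$, where $\delta>0$ depends only on $D$ and $v$.}

Choose $\delta$ such that $\delta\operatorname{vol}(D)\leq v/4$ and $24\,C_D\,\delta\leq v$. The complement of $Z_c(f)\cup Z_{c'}(f)$ has volume at least $v/2$. So there is a system of $k$ rooms, all of the same side $\eta\leq1$, with $k\eta^d\geq v/4$. Let $R\geq R_0$ be large in terms of the rooms and $\delta$. After applying Step~1 at finitely many points we may assume that $\supp f$ is $R$-free. The charts $c$ and $c'$ now belong to two manifolds, which are identified by an isomorphism that is the identity on the rooms.

By (Z2) there is a $\ZZ$-function $u\geq0$ with values in $(\delta/k,2\delta/k)$ on $\supp f$. Then $f$ is the sum of the $k$ heights $\min(f,ju)-\min(f,(j-1)u)$, each of which is at most $2\delta/k$. By Lemma~\ref{lem:pack}, the $j$th of these is equivalent to a height $g_j$ supported in the interior of the base of the $j$th room, with
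\[
\max g_j\leq\frac{2C_D\delta}{k\eta^m}\leq\frac{\eta}{3}.
\]
The support of $g_j$ is again $R$-free. By (Z2) there is a $\ZZ$-function $b_j$ whose graph over $\supp g_j$ lies in the open middle third of the room. The chart $(y,s)\mapsto(y,s+b_j(y))$ then places the lens of $g_j$ inside the room.

Together these charts give $c''$ and $g''$ as in~\eqref{eq:third}. We apply~\eqref{eq:third} in each of our two manifolds, taking $U$ to be the whole manifold. Only denominators greater than $R$ are needed, and $\Omega_0$ supplies these. Since our identification is the identity on the rooms, we get $B_c(f)\cong B_{c''}(g'')\cong B_{c'}(f)$.

\smallskip
\emph{Step 3.} In general, Step~1 with no rooms lets us assume that $\supp f$ is $R$-free for some $R>2/\delta$. Slicing as above, $f$ is then a finite sum of heights that are at most $\delta$. Apply Step~2 to each in turn.
\end{proof}

\begin{lem}\label{lem:plus}
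Let $B$ be a lattice $d$-sphere and $p$ a class of heights. There is a manifold obtained from $B$ by a sequence of insertions along straight walls with total class $p$. It is unique up to isomorphism; denote it by $B+p$. If $B'$ is another lattice $d$-sphere and $B+p\cong B'+p$, then $B\cong B'$.
\end{lem}

\begin{proof}
The link of a vertex in a triangulation of $B$ is a straight wall with points of every denominator. By (Z1) and (Z3) it carries a height $h$ of class $p$, and $B[h]$ proves existence. Consider any other sequence of insertions $f_1,\dots,f_k$ with total class $p$. After refining the sequence we may assume that $h=\sum h_j$, where $f_j$ and $h_j$ are given in suitable charts by the same height on $\RR^m$. Proposition~\ref{prop:cancel}, applied for $j=1,\dots,k$, gives uniqueness. For the last statement, decompose the heights on $B$ and $B'$ in the same way and remove the summands one at a time.
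\end{proof}

For $a\in G$, write $B\xrightarrow{a}B'$ if $B+p\cong B'+p'$ for some classes with $p-p'=a$. By Lemma~\ref{lem:plus} these arrows can be reversed and composed, and
\begin{equation}\label{eq:zero}
B\xrightarrow{0}B'\quad\text{implies}\quad B\cong B'.
\end{equation}
For a height $f$, let $e(f)(k)=k\sum f(y)$, where the sum is over the points $y$ with denominator dividing $k$. This counts the points with denominator dividing $k$ that are added by inserting $f$. It defines a homomorphism $e$ on $G$, and $B\xrightarrow{a}B'$ implies that $E_{B'}-E_B=e(a)$.

\subsection*{The Class of an Insertion}
It remains to connect any two lattice spheres by arrows whose labels are detected by $e$.

\begin{lem}\label{lem:paste}
Let $A_1,A_2,D_1,D_2$ be $m$-dimensional $\ZZ$-manifolds with the same boundary $H$. Suppose that they carry heights with the same restriction to $H$, and let $f_{ij}$ be the resulting height on $A_i\cup_HD_j$. Then $f_{11}+f_{22}=f_{12}+f_{21}$ in $G$.
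\end{lem}

\begin{proof}
Write the common restriction as $\sum u_l$. We choose the supports so small that each lies in half-space charts for all four manifolds, and we make these charts agree on $H$. On each manifold subtract in turn an extension of $u_l$ that is supported in the chart. To keep the remainder non-negative, take the minimum of any extension with the function that remains. For the summands with index $l$, the formula is an identity of functions on $\RR^m$.

The final remainders vanish on $H$. The class of such a function, extended by zero, does not depend on the manifold glued to $H$, because all choices are locally isomorphic.
\end{proof}

For a simplicial PL sphere $L$ of dimension $d-2$, let $\langle L\rangle\in G$ be the class of the height $\max(0,1-\deg)$ on $C(L)$, where $\deg$ is the sum of the coordinates. This is also the class of the barycentric coordinate of any vertex with link $L$ in a unimodular triangulation. Let $\Lambda\subset G$ be the subgroup generated by all the $\langle L\rangle$.

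\begin{lem}\label{lem:injective}
The homomorphism $e$ is injective on $\Lambda$.
\end{lem}

\begin{proof}
A bistellar move on $L$ replaces a ball $\sigma*\partial\tau$ by $\partial\sigma*\tau$, where $\tau$ has $j$ vertices and $\sigma$ has $d-j$. By Lemma~\ref{lem:paste} it changes $\langle L\rangle$ by an element $\gamma_j$ that depends only on $j$, and $\gamma_{d-j}=-\gamma_j$. If $2j=d$ then the two balls are unimodular triangulations of one lattice polytope, in which the vertices of $\sigma$ and of $\tau$ have equal sums. So in this case $\gamma_j=0$. Let $\gamma_0$ be the class given by the boundary of a simplex. By Pachner's theorem the $\gamma_j$ with $0\leq j<d/2$ generate $\Lambda$.

In terms of the $h$-polynomial of $L$, we have $\sum_ke(\langle L\rangle)(k)\,t^k=t\,h_L(t)/(1-t)^{d+1}$. The corresponding series for $\gamma_j$ is therefore
\[
\frac{t\,(t^j+t^{j+1}+\dots+t^{d-1-j})}{(1-t)^{d+1}},
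\]
and these series are linearly independent.
\end{proof}

The \emph{multiplicity} of a lattice simplex is its normalized volume. The \emph{complexity} of a lattice triangulation is the pair formed by the largest multiplicity of a maximal simplex and the number of maximal simplices that attain it. We order these pairs lexicographically.

\begin{lem}\label{lem:reduce}
Let $B$ be a triangulated lattice sphere of any dimension, with largest multiplicity $\mu>1$. Suppose that $B$ has no subdivision of smaller complexity. Then there are a subcomplex $S$, which is a ball containing a maximal simplex of multiplicity $\mu$, and a lattice annulus $T$, bounded by an inner and an outer copy of $\partial S$, such that:
\begin{enumerate}[\upshape(a)]
\item $T$, and the ball $S\cup T$ glued along the inner copy, have triangulations with all multiplicities less than $\mu$, in which each boundary component is a full subcomplex with its given triangulation;
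\item splicing $T$ into $B$ along $\partial S$ amounts to inserting $\partial S\times[0,3]$ and then inserting the constant height $1$ along a wall. This wall bounds a ball in $\partial S\times[0,1]$, and its manifold $Y$ is a lattice sphere.
\end{enumerate}
\end{lem}

\begin{proof}
A simplex of multiplicity $\mu$ has a face $\tau$, with vertices $v_0,\dots,v_k$, whose cone contains a lattice point $\sum b_iv_i$ with all $b_i\in(0,1)$. The sum of the $b_i$ is an integer between $1$ and $k$. Subtracting $1$ from suitably many of $b_2,\dots,b_k$ gives a lattice point $p=\sum a_iv_i$ in the affine span of $\tau$, with $0<|a_i|<1$ and $a_0,a_1>0$. Moving $p$ towards $v_0$, we may assume that $u=p-v_0$ is primitive. Some $a_i$ is negative, since otherwise subdividing at $p$ would lower the complexity.

Let $S$ be the star of $\tau$. The vector $u$ makes sense in every maximal simplex of $S$. It is parallel to no simplex of $\partial S$, because each of these omits a vertex of $\tau$. Let $A\subset\partial S$ be the ball formed by the facets that omit either $v_0$ or some $v_i$ with $a_i<0$.

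Insert $\partial S\times[0,3]$, with $S$ attached at level $0$. The sphere $W=\partial(A\times[0,1])$ has cells $F\times J$, where $F$ is a simplex of $A$ and $J$ is a face of $[0,1]$. Cut along $W$ and insert the cylinder with cells $(F+[0,u])\times J$, attaching the cells $(F+u)\times J$ to $A\times[0,1]$. The two insertions together form $T$.

The cells $(F\bmod u)\times J$ form a lattice sphere $Y$. Choose a unimodular subdivision of $\Sigma_Y$ and lift the generators of its rays. This identifies the union of the cells $(F+\RR u)\times J$ with $Y\times\RR$, and $W$ with a graph. By Lemma~\ref{lem:charts}, applied to each side, $W$ is a wall. The cylinder is the lens of the constant height $1$. This proves~(b).

Give $\partial S\times[0,3]$, and then the cylinder, the staircase triangulations determined by orderings of the vertices in which $v_0$ comes first. Let $F$ be the facet of $\partial S$ obtained by omitting $v_i$ from a maximal simplex $\sigma$ of $S$. The lattice distance from $v_i$ to $F$ is at least $2$, since $a_i\notin\ZZ$. So $F$ has multiplicity less than $\mu$, as do the simplices of $F\times[0,3]$. The multiplicity of a simplex of $F+[0,u]$ is that of $\sigma$ times $|a_i|$, or times $1-a_0$ if $i=0$. The multiplicity of a simplex of $(E+[0,u])\times[0,1]$, for $E\subset F$, divides this number. Thus $T$ is as required.

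If $F$ omits $v_i$ with $a_i<0$, then the first simplex of $F+[0,u]$ is the cone from $p$ over $F$. These cones and $S$ together form one of the two triangulations of the circuit $\{v_0,\dots,v_k,p\}$, joined with the link of $\tau$. Replace it by the other, whose simplices omit a vertex $v_i$ with $a_i>0$. The new multiplicities are at most $a_i\mu<\mu$. Every new simplex contains $\{p\}\cup\{v_i:a_i<0\}$. This set was not a face before, because $\{v_0\}\cup\{v_i:a_i<0\}$ is not a face of $A$. So the result is a simplicial complex, and it triangulates $S\cup T$ as required.
\end{proof}

\begin{lem}\label{lem:constant}
For every lattice $m$-sphere $Y$, the class $[Y]$ of the constant height $1$ lies in $\Lambda$.
\end{lem}

\begin{proof}
We use induction on the complexity of a triangulation. If the triangulation is unimodular then $1$ is the sum of the barycentric coordinates. Otherwise we may take $S$ and $T$ as in Lemma~\ref{lem:reduce}. Let $A_1=S$ and $A_2=S\cup T$. Let $D_1$ be the closure of $Y\setminus S$, and let $D_2$ be the ball obtained by gluing $T$ to $S\cup T$ along their outer boundaries. Then $A_1\cup D_1=Y$, and the other three spheres $A_i\cup D_j$ have triangulations of smaller complexity. Now apply Lemma~\ref{lem:paste}.
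\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Suppose first that a lattice $d$-sphere $B$ is as in Lemma~\ref{lem:reduce}, and let $B_1$ be the result of splicing in $T$. Choose a height $f'$ of class $[Y]$ on the straight wall $\partial S\times\{2\}$, whose support omits some irrational point. In $B+3[\partial S]$, the complement of $\supp f'$ and of the ball in Lemma~\ref{lem:reduce}(b) is connected. It contains an open edge of length one, hence $\varphi(q)$ points of each denominator $q\geq2$. Lemma~\ref{lem:transfer} gives $B_1\cong B+(3[\partial S]+[Y])$. This class lies in $\Lambda$ by Lemma~\ref{lem:constant}, and $B_1$ has smaller complexity than $B$. By induction, every lattice $d$-sphere is joined by an arrow labelled in $\Lambda$ to a sphere with a unimodular triangulation.

Next let $B$ be unimodular, and let $ab$ be an edge with link $L$. Insert the barycentric coordinate of $b$ along the link of $a$. The lens is the unimodular complex $[b,b']*L$. The result is thus the complex obtained by subdividing the edge $ab$, with every simplex again unimodular. By Alexander's theorem, any two unimodular spheres are joined by an arrow labelled in $\Lambda$.

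Hence $B\xrightarrow{a}B'$ with $a\in\Lambda$, for any two lattice $d$-spheres. If $E_B=E_{B'}$ then $e(a)=0$. Lemma~\ref{lem:injective} gives $a=0$, and~\eqref{eq:zero} gives $B\cong B'$.
\end{proof}

\section*{Examples}

\subsection*{Surfaces}
The sixteen reflexive polygons fall into seven classes, one for each degree from $3$ to $9$. The surfaces $\PP^1\times\PP^1$ and $F_1$ have polygons that are not mutation equivalent~\cite{KNP}, but both degenerate to the cone over a cycle of eight lines. So the map $\psi$ in Theorem~\ref{thm:A} cannot always be factored into mutations of convex polytopes.

\subsection*{Quadrics}
The smooth quadric of dimension $n\geq2$ degenerates to the toric quadric $x_0x_1=x_2x_3$. Its Hilbert polynomial is $(2k+1)\binom{nk+n-1}{n-1}$, which is also that of $\PP^1\times\PP^{n-1}$. These two manifolds are therefore qG-deformation equivalent, although for $n\geq3$ they differ in Picard rank and in Fano index.

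\subsection*{Fano Fourfolds}
In dimension four the Hilbert polynomial is determined by $(-K_X)^4$ and $h^0(X,-K_X)$. These two integers thus classify, up to qG-deformation equivalence, the toric varieties given by the $473{,}800{,}776$ reflexive $4$-polytopes~\cite{KS} together with all of their smoothings.

\subsection*{Calabi--Yau Threefolds}
For a smooth Calabi--Yau threefold we have $\chi(X,L^k)=\frac16L^3k^3+\frac1{12}(c_2\cdot L)k$. Suppose that $(X,L)$ and $(X',L')$ are of class TG, with $c_2\cdot L$ and $c_2\cdot L'$ positive. By Theorem~\ref{thm:B}, some $(X,L^a)$ is deformation equivalent to some $(X',L'^b)$ if and only if the single number $(c_2\cdot L)^3/L^3$ is the same for both.

\begin{thebibliography}{99}

\bibitem{ACC} M.~Akhtar, T.~Coates, A.~Corti, L.~Heuberger, A.~Kasprzyk, A.~Oneto, A.~Petracci, T.~Prince and K.~Tveiten, Mirror symmetry and the classification of orbifold del Pezzo surfaces, \emph{Proc. Amer. Math. Soc.} 144 (2016), 513--527.

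\bibitem{ACGK} M.~Akhtar, T.~Coates, S.~Galkin and A.~Kasprzyk, Minkowski polynomials and mutations, \emph{SIGMA} 8 (2012), 094.

\bibitem{Alex} J.~W.~Alexander, The combinatorial theory of complexes, \emph{Ann. of Math.} 31 (1930), 292--320.

\bibitem{ABB} K.~Ascher, D.~Bejleri, H.~Blum, K.~DeVleming, G.~Inchiostro, Y.~Liu and X.~Wang, Moduli of boundary polarized Calabi--Yau pairs, arXiv:2307.06522.

\bibitem{BK} U.~Betke and M.~Kneser, Zerlegungen und Bewertungen von Gitterpolytopen, \emph{J. Reine Angew. Math.} 358 (1985), 202--208.

\bibitem{BL} H.~Blum and Y.~Liu, Good moduli spaces for boundary polarized Calabi--Yau surface pairs, arXiv:2407.00850.

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay Rings}, Cambridge University Press, 1993.

\bibitem{CI} J.~A.~Christophersen and N.~O.~Ilten, Hilbert schemes and toric degenerations for low degree Fano threefolds, arXiv:1202.0510.

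\bibitem{Corti} A.~Corti, Cluster varieties and toric specializations of Fano varieties, preprint, 2023.

\bibitem{EHS} J.~Erbe, C.~Haase and F.~Santos, Ehrhart-equivalent 3-polytopes are equidecomposable, \emph{Proc. Amer. Math. Soc.} 147 (2019), 5373--5383.

\bibitem{GU} S.~Galkin and A.~Usnich, Mutations of potentials, preprint IPMU 10-0100, 2010.

\bibitem{Gre} P.~Greenberg, Piecewise $SL_2\ZZ$ geometry, \emph{Trans. Amer. Math. Soc.} 335 (1993), 705--720.

\bibitem{GS} M.~Gross and B.~Siebert, From real affine geometry to complex geometry, \emph{Ann. of Math.} 174 (2011), 1301--1428.

\bibitem{HM} C.~Haase and T.~B.~McAllister, Quasi-period collapse and $GL_n(\ZZ)$-scissors congruence in rational polytopes, \emph{Contemp. Math.} 452 (2008), 115--122.

\bibitem{Har} R.~Hartshorne, Connectedness of the Hilbert scheme, \emph{Publ. Math. IH\'ES} 29 (1966), 5--48.

\bibitem{Ilten} N.~O.~Ilten, Mutations of Laurent polynomials and flat families with toric fibers, \emph{SIGMA} 8 (2012), 047.

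\bibitem{KNP} A.~Kasprzyk, B.~Nill and T.~Prince, Minimality and mutation-equivalence of polygons, \emph{Forum Math. Sigma} 5 (2017), e18.

\bibitem{KS} M.~Kreuzer and H.~Skarke, Complete classification of reflexive polyhedra in four dimensions, \emph{Adv. Theor. Math. Phys.} 4 (2000), 1209--1230.

\bibitem{LTT} F.~Liu, J.~Tang and S.~Tao, Ehrhart-equivalent lattice polytopes are $GL_d(\ZZ)$-equidecomposable, arXiv:2612.05174.

\bibitem{LN} F.~H.~Lutz and E.~Nevo, Stellar theory for flag complexes, arXiv:1302.5197.

\bibitem{Pachner} U.~Pachner, P.L. homeomorphic manifolds are equivalent by elementary shellings, \emph{European J. Combin.} 12 (1991), 129--145.

\bibitem{Reid} M.~Reid, The moduli space of 3-folds with $K=0$ may nevertheless be irreducible, \emph{Math. Ann.} 278 (1987), 329--334.

\bibitem{RS} C.~P.~Rourke and B.~J.~Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

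\bibitem{Wagner} K.~Wagner, Bemerkungen zum Vierfarbenproblem, \emph{Jahresber. Deutsch. Math.-Verein.} 46 (1936), 26--32.

\bibitem{Zylev} V.~B.~Zylev, Equicomposability of equicomplementable polyhedra, \emph{Dokl. Akad. Nauk SSSR} 161 (1965), 515--516.

\end{thebibliography}

\end{document}
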